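\documentclass[a4paper]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\scal}[2]{\langle{#1},{#2}\rangle}
\newcommand{\CP}{C_\mathrm{P}}
\newcommand{\CLS}{C_\mathrm{LS}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ric}{Ric}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Transport form of the KLS problem}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}

\title{Lipschitz bounds for the Brenier map\\ onto log-concave probability measures}
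\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove dimension-free Sobolev bounds for the Brenier map from the standard Gaussian measure onto an arbitrary isotropic log-concave measure on $\R^n$. They imply that the operator norm of its derivative is $O(\sqrt{\log n})$ on average, which is optimal. When the target is uniform on a convex body, the Lipschitz constant of the map equals the subgaussian constant of linear functions, up to a factor $O(\log n)$. We also show that every isotropic log-concave measure, conditioned on a suitable convex set of measure at least $1-1/n$, is an $O(\log^{3/2}n)$-Lipschitz image of the Gaussian measure.
\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure on $\R^n$ with a log-concave density, and let $Y$ be a random vector of law $\mu$. We measure the size of linear functions of $Y$ by two numbers:
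\begin{itemize}
\item $\sigma(\mu)$, the least $a$ such that $\Var\scal{Y}{\theta}\le a^2|\theta|^2$ for all $\theta\in\R^n$,
\item $\psi(\mu)$, the least $a\le\infty$ such that $\E\, e^{\scal{Y-\E Y}{\theta}}\le e^{a^2|\theta|^2/2}$ for all $\theta\in\R^n$.
\end{itemize}
Thus $\sigma(\mu)\le\psi(\mu)$, and $\sigma(\mu)=1$ if $\mu$ is isotropic, that is, centered with identity covariance. The Poincar\'e constant $\CP(\mu)$ and the logarithmic Sobolev constant $\CLS(\mu)$ are the optimal constants in
\[
\Var_\mu f\le \CP(\mu)\int|\nabla f|^2d\mu,
\qquad
\Ent_\mu (f^2)\le \CLS(\mu)\int|\nabla f|^2d\mu .
\]
One always has $\sigma(\mu)^2\le\CP(\mu)\le\CLS(\mu)/2$. Kannan, Lov\'asz and Simonovits \cite{KLS} conjectured that the first of these inequalities can be reversed up to a universal factor.

A classical way to prove such a bound is to write $\mu$ as the image of a simpler measure. Huet \cite{Huet} treated convex bodies of revolution in this way, using the map $(s,u)\mapsto su$ and a theorem of E.~Milman \cite{Mil09} by which it suffices to control the derivative of the map on average. If $T$ pushes the standard Gaussian measure $\gamma$ forward to $\mu$, the same theorem gives
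\begin{equation}\label{eq:average}
\CP(\mu)\le C\int\|\nabla T\|_\op^2\,d\gamma .
\end{equation}
A uniform bound on $\nabla T$ gives much more. It yields
\begin{equation}\label{eq:lower}
\psi(\mu)\le\Lip(T),
\end{equation}
and it transfers to $\mu$ the Gaussian isoperimetric inequality, lower bounds on the whole spectrum \cite{Mil18}, and Pisier's inequality with values in any Banach space \cite{Pisier}.

The KLS conjecture has recently been proved, and so has its logarithmic Sobolev counterpart. We use both results as black boxes.

\begin{theorem}[Balasubramanian--Kasiviswanathan \cite{BK}, Bizeul--Klartag--Lehec \cite{BKL}, Song--Zhang \cite{SZ}]\label{thm:KLS}
There is a universal constant $C$ such that $\CP(\mu)\le C\sigma(\mu)^2$ for every log-concave probability measure $\mu$ on $\R^n$.
\end{theorem}

\begin{theorem}[OpenAI \cite{LSI}]\label{thm:LSI}
There is a universal constant $C$ such that $\CLS(\mu)\le C\psi(\mu)^2$ for every probability measure $\mu$ on $\R^n$ with a log-concave density.
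\end{theorem}

These statements do not provide a transport map. The natural candidate is the Brenier map, the unique gradient of a convex function which pushes $\gamma$ forward to $\mu$ (see \cite{Villani}). Kolesnikov \cite{KolSurvey} proposed to approach the KLS conjecture through averaged bounds on its derivative; see also \cite{MS24}. This leads to the following problem.

\begin{question}
Is the derivative of the Brenier map from $\gamma$ to a log-concave measure $\mu$ controlled, on average or uniformly, by the one-dimensional marginals of $\mu$?
\end{question}

Caffarelli's theorem \cite{Caf} says that the Brenier map is a contraction when $\mu=e^{-W}dy$ with $\nabla^2W\ge\Id$. It gives nothing as soon as $W$ is flat somewhere. For the uniform measure on a convex body of diameter $D$, Kolesnikov \cite{KolSurvey} obtained $\Lip(T)\le C\sqrt n\,D$. Klartag and Kolesnikov \cite{KK} proved that the logarithm of each eigenvalue of $\nabla T$ has variance at most $4$, which controls the fluctuations of the eigenvalues but not their size. For other maps, Mikulincer and Shenfeld proved a Lipschitz bound of order $D$ \cite{MS23} and, when the source is the Wiener measure, an averaged bound polylogarithmic in $n$ \cite{MS24}.

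In Section \ref{sec:general}, we show that the Brenier map onto any log-concave measure satisfies
\[
\frac1n\int\Tr\exp\Big(c\,\frac{(\nabla T)^2}{\sigma(\mu)^2}\Big)d\gamma\le2
\qquad\text{and}\qquad
\int\|\nabla T\|_\op^2\,d\gamma\le C\sigma(\mu)^2\log(n+1).
\]
Section \ref{sec:compact} is devoted to measures whose support has finite diameter $D$, for which we prove
\[
\psi(\mu)\le\Lip(T)\le C\min\Big\{\sqrt{\sigma(\mu)D},\ \psi(\mu)\log\Big(2+\frac D{\psi(\mu)}\Big)\Big\}.
\]
Each of these upper bounds has the optimal order. For a convex body, it follows that no transport map from a Gaussian measure has a better Lipschitz constant than the Brenier map by more than a factor $C\log(n+1)$. In Section \ref{sec:restriction}, we show that any log-concave measure becomes a $C\sigma(\mu)\log^{3/2}n$-Lipschitz image of $\gamma$ once it is conditioned on a suitable convex set of measure at least $1-1/n$. Theorem \ref{thm:LSI} is needed only for the upper bound involving $\psi(\mu)$ and for Section \ref{sec:restriction}.

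The proofs use the diffusion semigroup $P_t$ of the Riemannian metric $\nabla T$, which was studied by Kolesnikov \cite{KolHess}. The computation behind Caffarelli's theorem gives $\nabla T\le P_t(\nabla T)+t\,\Id$ for every convex $W$, so that $\nabla T$ is bounded by the time this diffusion needs to mix. We then observe that the curvature of the Gaussian source dominates the Euclidean Dirichlet form of the target. Hence the diffusion mixes in the square root of the time given by the functional inequalities of $\mu$. A similar square root appears in Klartag's improved Lichnerowicz inequality \cite{Kla23}, and the analogous metric for moment measures underlies the sharp thin-shell bound presented in \cite{CK}.

Throughout, log-concave measures have a density, and $c$, $C$ are positive universal constants which may change from line to line. Inequalities between symmetric matrices are in the sense of quadratic forms. For a matrix-valued function $F$ on $\R^n$, possibly constant or scalar, we write $\|F\|_p=(\int\Tr|F|^p\,d\gamma)^{1/p}$. These norms satisfy H\"older's inequality. We shall also need the Birman--Koplienko--Solomyak inequality (see \cite{Ando}): for positive semidefinite matrices $A$, $A'$ and $r\ge1$,
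\begin{equation}\label{eq:BKS}
\Tr\big|A^{1/r}-A'^{\,1/r}\big|^{2r}\le\Tr(A-A')^2 .
\end{equation}

\section{General log-concave measures}\label{sec:general}

Let $T=\nabla\Phi$ be the Brenier map from $\gamma$ to a log-concave probability measure $\mu$ on $\R^n$, and let $M=\nabla T=\nabla^2\Phi$ be its distributional derivative.

\begin{theorem}\label{thm:sobolev}
The derivative $M$ is a function, and for every $p\ge2$ and every symmetric matrix $B$,
\begin{equation}\label{eq:sobolev}
\|BMB\|_p\le C\sigma(\mu)\sqrt p\ \|B^2\|_p .
\end{equation}
In particular,
\[
\frac1n\int\Tr e^{cM^2/\sigma(\mu)^2}\,d\gamma\le2
\qquad\text{and}\qquad
\int\|M\|_\op^2\,d\gamma\le C\sigma(\mu)^2\log(n+1).
\]
\end{theorem}

We first work under qualitative assumptions, which are removed at the end of the section.

\begin{definition}
A probability measure $\mu=e^{-W}dy$ on $\R^n$ is \emph{regular} if $W$ is smooth and $\varepsilon\,\Id\le\nabla^2W\le\varepsilon^{-1}\Id$ for some $\varepsilon>0$.
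\end{definition}

Assume that $\mu$ is regular. Then $T$ is a smooth diffeomorphism of $\R^n$ by Caffarelli's regularity theory (see \cite{CEF}). The contraction theorem, applied to $T$ and to $T^{-1}$, gives $\varepsilon^{1/2}\Id\le M\le\varepsilon^{-1/2}\Id$ (see \cite{Caf,KolSurvey}). Write $M^{ij}$ for the entries of $M^{-1}$, and set
\[
\partial^if=\sum_jM^{ij}\partial_jf,
\qquad
\LL f=\sum_{i,j}M^{ij}\partial_{ij}f-\scal{\nabla W(T)}{\nabla f}.
\]
Since $\partial^if=\partial_i(f\circ T^{-1})\circ T$, the functional inequalities of $\mu$ read
\begin{equation}\label{eq:pulled}
\Var_\gamma f\le\CP(\mu)\int\sum_i(\partial^if)^2d\gamma,
\qquad
\Ent_\gamma(f^2)\le\CLS(\mu)\int\sum_i(\partial^if)^2d\gamma .
\end{equation}
Differentiating the Monge--Amp\`ere equation $\log\det M=W(T)-|x|^2/2+\mathrm{const}$ once and twice in a direction $\theta$, we get
\begin{align}
\LL\scal{T}{\theta}&=-\scal{x}{\theta},\label{eq:first}\\
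\LL\scal{M\theta}{\theta}&=\Tr\big[(M^{-1}\partial_\theta M)^2\big]+\scal{\nabla^2W(T)M\theta}{M\theta}-|\theta|^2\ \ge\ -|\theta|^2.\label{eq:second}
\end{align}
By \eqref{eq:first}, $\sum_i\partial_iM^{ij}=(M^{-1}x)_j-(\partial_jW)(T)$. Hence, for compactly supported $g$,
\begin{equation}\label{eq:ibp}
\int g\,\LL f\,d\gamma=-\int\scal{M^{-1}\nabla f}{\nabla g}\,d\gamma .
\end{equation}
So $\LL$ is the weighted Laplacian of the Riemannian manifold $(\R^n,M)$ equipped with the measure $\gamma$. This manifold is complete, since $M\ge\varepsilon^{1/2}\Id$. Its Bakry--\'Emery tensor was computed by Kolesnikov \cite{KolHess} (see also \cite{KK}): for a tangent vector $\xi\in\R^n$,
\begin{equation}\label{eq:ricci}
\Ric(\xi,\xi)=\frac14\Tr\big[(M^{-1}\partial_\xi M)^2\big]+\frac12\scal{\nabla^2W(T)M\xi}{M\xi}+\frac12|\xi|^2\ \ge\ \frac12|\xi|^2 .
\end{equation}
The norm on the right is the Euclidean one.

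Let $P_t=e^{t\LL}$. It is symmetric with respect to $\gamma$. Since $\Ric\ge0$, the associated diffusion $(Z_t)$ does not explode, and $P_t$ does not increase the Riemannian Lipschitz constant of a bounded function (see \cite{BGL}). We let $P_t$ act on matrices entry by entry.

\begin{lemma}\label{lem:sub}
If $\mu$ is regular, then $M\le P_tM+t\,\Id$ for all $t\ge0$, and $\int M\,d\gamma\le\sigma(\mu)\,\Id$.
\end{lemma}

\begin{proof}
Let $|\theta|=1$ and $h=\scal{M\theta}{\theta}$. By \eqref{eq:second}, $h(Z_t)+t$ is a local submartingale. It is bounded on bounded time intervals, so $h\le P_th+t$. Gaussian integration by parts gives $\int h\,d\gamma=\int\scal{T}{\theta}\scal{x}{\theta}\,d\gamma$. This is the covariance of two variables whose variances are at most $\sigma(\mu)^2$ and $1$.
\end{proof}

To estimate the mixing time, we use matrix versions of $\varphi$-entropies, as in Chen and Tropp \cite{CT}. Let $\varphi(s)=s^r$ with $1<r\le2$, or $\varphi(s)=s\log s$. For $A$ positive definite and $V$ symmetric, put
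\begin{equation}\label{eq:Q}
Q_A(V)=\frac{d^2}{ds^2}\Big|_{s=0}\Tr\varphi(A+sV)=\sum_{i,j}V_{ij}^2\int_0^1\varphi''\big(\tau a_i+(1-\tau)a_j\big)\,d\tau ,
\end{equation}
where the entries $V_{ij}$ are taken in an eigenbasis of $A$, with eigenvalues $a_i$. We denote by $Q_A(V,V')$ the associated bilinear form.

The function $(A,V)\mapsto Q_A(V)$ is jointly convex. Indeed, $Q_A(V)=\int_0^1\scal{V}{\varphi''(\mathcal A_\tau)V}\,d\tau$ for the Hilbert--Schmidt product, where the positive operator $\mathcal A_\tau:V\mapsto\tau AV+(1-\tau)VA$ depends linearly on $A$. Moreover $\varphi''$ is either constant or a positive mixture of the functions $s\mapsto(s+u)^{-1}$, $u\ge0$, and $(\mathcal A,V)\mapsto\scal{V}{(\mathcal A+u)^{-1}V}$ is jointly convex.

We call \emph{admissible} a smooth function $F$ on $\R^n$, with values in symmetric matrices of some fixed size, which is bounded together with its first derivatives and satisfies $F\ge\eta\,\Id$ for some $\eta>0$. Then $F_t=P_tF$ is admissible, with bounds uniform in $t$. Set
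\[
q_t=\sum_{i,j}M^{ij}\,Q_{F_t}(\partial_iF_t,\partial_jF_t),
\qquad
k_t=\sum_iQ_{F_t}(\partial^iF_t),
\]
\[
H(t)=\int\Tr\varphi(F_t)\,d\gamma,\qquad I(t)=\int q_t\,d\gamma,\qquad J(t)=\int k_t\,d\gamma .
\]
Thus $I$ is an energy for the metric $M$, whereas $J$ is the Euclidean energy of $F_t\circ T^{-1}$ under $\mu$.

\begin{lemma}\label{lem:dissipation}
If $\mu$ is regular and $F$ is admissible, then for $0\le s\le t$,
\[
H(s)-H(t)=\int_s^tI(u)\,du
\qquad\text{and}\qquad
I(s)-I(t)\ge\int_s^tJ(u)\,du .
\]
\end{lemma}

\begin{proof}
Since $(\LL-\partial_t)F_t=0$, the chain rule gives $(\LL-\partial_t)\Tr\varphi(F_t)=q_t$. We claim that
\begin{equation}\label{eq:bochner}
(\LL-\partial_t)q_t\ge k_t .
\end{equation}
Fix a point $x_0$. Near $x_0$, take a frame $(e_a)$ which is orthonormal for $M$ and parallel along the geodesics issued from $x_0$. Let $V_a$ be the derivative of $F_t$ along $e_a$. We have $\sum_ae_a^ie_a^j=M^{ij}$, so $q_t=\sum_aQ_{F_t}(V_a)$ near $x_0$. The Bochner--Weitzenb\"ock formula, applied to each entry of $F_t$, gives
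\[
(\LL-\partial_t)V_a=\sum_b\Ric(e_a,e_b)V_b\qquad\text{at }x_0 .
\]
Apply the chain rule to $Q_{F_t}(V_a)$, seen as a function of the pair $(F_t,V_a)$. The second-order terms are nonnegative by joint convexity. Using \eqref{eq:ricci} and the fact that the matrix $\big(Q_{F_t}(V_a,V_b)\big)_{a,b}$ is positive semidefinite, we obtain at $x_0$
\[
(\LL-\partial_t)q_t\ge2\sum_{a,b}\Ric(e_a,e_b)\,Q_{F_t}(V_a,V_b)
\ge\sum_{a,b}\scal{e_a}{e_b}\,Q_{F_t}(V_a,V_b)
=\sum_iQ_{F_t}\Big(\sum_ae_a^iV_a\Big).
\]
As $\sum_ae_a^iV_a=\partial^iF_t$, this is \eqref{eq:bochner}.

Now start $Z$ from $\gamma$, and apply It\^o's formula to $\Tr\varphi(F_{t-u}(Z_u))$ and to $q_{t-u}(Z_u)$ for $0\le u\le t-s$. The functions $\Tr\varphi(F_t)$, $q_t$ and $k_t$ are uniformly bounded. Localization and dominated convergence therefore give both assertions.
\end{proof}

We can now bound $M$ in terms of the Poincar\'e constant.

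\begin{proposition}\label{prop:poincare}
If $\mu$ is regular, then for every $p\ge2$ and every symmetric matrix $B$,
\[
\|BMB\|_p\le9\sqrt{p\,\CP(\mu)}\ \|B^2\|_p .
\]
\end{proposition}

\begin{proof}
Write $N=BMB$, $r=p/(p-1)$, $\CP=\CP(\mu)$ and $\sigma=\sigma(\mu)$. Since $N$ is bounded and positive semidefinite, $\|N\|_p$ is finite and equals the supremum of $\int\Tr(NF)\,d\gamma$ over admissible $F$ with $\|F\|_r=1$. Fix such an $F$ and take $\varphi(s)=s^r$. Then $H(0)=1$ and $H,I\ge0$, so Lemma \ref{lem:dissipation} gives
\[
\int_0^\infty uJ(u)\,du=\int_0^\infty\!\!\int_s^\infty J(u)\,du\,ds\le\int_0^\infty I(s)\,ds\le1 .
\]
Hence there is a time $t\le\sqrt{8p\CP}$ such that $J(t)\le1/(4p\CP)$.

Let $G=F_t^{r/2}$ and $\overline G=\int G\,d\gamma$. In an eigenbasis of $A$, the differential of $A\mapsto A^{r/2}$ multiplies the entry $V_{ij}$ by $\frac r2\int_0^1(\tau a_i+(1-\tau)a_j)^{r/2-1}d\tau$. By Jensen's inequality and \eqref{eq:Q},
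\[
\sum_i\Tr(\partial^iG)^2\le\frac{r^2/4}{r(r-1)}\,k_t=\frac p4\,k_t .
\]
Applying \eqref{eq:pulled} to each entry of $G$, we get $\|G-\overline G\|_2^2\le p\CP J(t)/4\le1/16$. By \eqref{eq:BKS} and $r\le2$,
\begin{equation}\label{eq:close}
\big\|G^{1/r}-\overline G^{\,1/r}\big\|_{2r}\le16^{-1/(2r)}\le\frac12 .
\end{equation}
We also have $\Tr\overline G^{\,2}\le\|G\|_2^2=H(t)\le1$. The second part of Lemma \ref{lem:sub} and H\"older's inequality then give
\begin{equation}\label{eq:mean}
\big\|N^{1/2}\overline G^{\,1/r}\big\|_2^2\le\sigma\Tr\big(B^2\,\overline G^{\,2/r}\big)\le\sigma\|B^2\|_p .
\end{equation}
Since $F_t=G^{2/r}$ and $\frac1{2p}+\frac1{2r}=\frac12$, it follows from \eqref{eq:close} and \eqref{eq:mean} that
\begin{align*}
\int\Tr(NF_t)\,d\gamma=\big\|N^{1/2}G^{1/r}\big\|_2^2
&\le2\big\|N^{1/2}\overline G^{\,1/r}\big\|_2^2+2\|N\|_p\,\big\|G^{1/r}-\overline G^{\,1/r}\big\|_{2r}^2\\
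&\le2\sigma\|B^2\|_p+\frac12\|N\|_p .
\end{align*}
Finally, $N\le P_tN+tB^2$ by Lemma \ref{lem:sub}, and $P_t$ is symmetric. Thus
\[
\int\Tr(NF)\,d\gamma\le t\|B^2\|_p+\int\Tr(NF_t)\,d\gamma\le\big(\sqrt{8p\CP}+2\sigma\big)\|B^2\|_p+\frac12\|N\|_p .
\]
We take the supremum over $F$, and use $\sigma\le\sqrt{p\CP/2}$ and $2(\sqrt8+\sqrt2)<9$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sobolev}]
For large $k$, let $\nu_k$ be the probability measure proportional to $e^{-|y|^2/k^3}\mathbf 1_{\{|y|\le k\}}\,\mu(dy)$. Let $\mu_k$ be the law of $Y_k+X/k$, where $Y_k$ and $X$ are independent of laws $\nu_k$ and $\gamma$. The measure $\mu_k$ is regular: its potential is smooth with Hessian at most $k^2\Id$, and strong log-concavity is preserved by convolution. For large $k$ we have $\nu_k\le2\mu$. Moreover $\mu_k\to\mu$ weakly and with second moments, so $\sigma(\mu_k)\to\sigma(\mu)$.

The corresponding Brenier maps $T_k$ converge to $T$ in $\gamma$-probability \cite[Corollary 5.23]{Villani}. They are bounded in $L^2(\gamma)$, so they converge in $L^1(\gamma)$, and $M_k=\nabla T_k\to M$ in the sense of distributions. By Proposition \ref{prop:poincare} with $B=\Id$ and Theorem \ref{thm:KLS}, the sequence $(M_k)$ is bounded in $L^p(\gamma)$. Therefore $M\in L^p(\gamma)$ and
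\begin{equation}\label{eq:weak}
M_k\longrightarrow M\quad\text{weakly in $L^p(\gamma)$, for all }2\le p<\infty .
\end{equation}
Now \eqref{eq:sobolev} follows from Proposition \ref{prop:poincare} and Theorem \ref{thm:KLS} by lower semicontinuity. For $B=\Id$ it reads
\begin{equation}\label{eq:moments}
\int\Tr M^p\,d\gamma\le n\big(C\sigma(\mu)\sqrt p\big)^p .
\end{equation}
The last two assertions are obtained by expanding the exponential and by taking $p=2+\log n$.
\end{proof}

\begin{remark}
If $\mu$ is a product of standard exponential laws, then $\sigma(\mu)=1$ and $M$ is diagonal, with
\[
M_{ii}(x)=e^{-x_i^2/2}\Big/\int_{x_i}^\infty e^{-s^2/2}ds\ \ge\ x_i .
\]
So the orders $\sqrt p$ and $\log(n+1)$ in Theorem \ref{thm:sobolev} are optimal. In particular \eqref{eq:average}, applied to the Brenier map, can lose a factor of order $\log n$, and it never loses more.
\end{remark}

\section{Compactly supported measures and convex bodies}\label{sec:compact}

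When the support of $\mu$ is bounded, the same semigroup gives uniform estimates.

\begin{theorem}\label{thm:lip}
Let $\mu$ be a log-concave probability measure whose support has diameter at most $D$. Then the Brenier map from $\gamma$ to $\mu$ satisfies
\[
\psi(\mu)\le\Lip(T)\le C\min\Big\{\sqrt{\sigma(\mu)D},\ \psi(\mu)\log\Big(2+\frac D{\psi(\mu)}\Big)\Big\}.
\]
\end{theorem}

For the uniform measure $\mu_K$ on a convex body $K\subset\R^n$, one may take $D=2(n+1)\sigma(\mu_K)$ by \cite{KLS}. As $\sigma(\mu_K)\le\psi(\mu_K)$, we deduce the following.

\begin{corollary}
The Brenier map from $\gamma$ to $\mu_K$ satisfies
\[
\psi(\mu_K)\le\Lip(T)\le C\log(n+1)\,\psi(\mu_K)
\qquad\text{and}\qquad
\Lip(T)\le C\sqrt n\,\sigma(\mu_K).
\]
\end{corollary}

The proof of Theorem \ref{thm:lip} requires two more estimates on the scalar function $h=\scal{M\theta}{\theta}$, where $\theta$ is a fixed unit vector. Proposition \ref{prop:poincare}, with $B$ the orthogonal projection onto $\R\theta$, already gives
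\begin{equation}\label{eq:hp}
\|h\|_p\le9\sqrt{p\,\CP(\mu)}\qquad(p\ge2)
\end{equation}
for regular $\mu$. A logarithmic Sobolev inequality improves the growth in $p$.

\begin{lemma}\label{lem:logp}
If $\mu$ is regular, then $\|h\|_p\le\big(9+\frac12\log p\big)\sqrt{\CLS(\mu)}$ for all $p\ge2$.
\end{lemma}

\begin{proof}
Let $\kappa=2/\sqrt{\CLS(\mu)}$. Apply Lemma \ref{lem:dissipation} with $\varphi(s)=s\log s$ to a scalar admissible $F$ with $\int F\,d\gamma=1$. Then $H(t)=\Ent_\gamma F_t$, and \eqref{eq:pulled} for $\sqrt{F_t}$ gives $J\ge\kappa^2H$. In the sense of Stieltjes measures,
\[
d(I-\kappa H)\le(-J+\kappa I)\,dt\le\kappa(I-\kappa H)\,dt .
\]
So $e^{-\kappa t}(I-\kappa H)$ is nonincreasing. It tends to $0$ because $I$ and $H$ are bounded. Hence $I(0)\ge\kappa H(0)$, which by homogeneity and density is the inequality
\[
\Ent_\gamma(f^2)\le2\sqrt{\CLS(\mu)}\int\scal{M^{-1}\nabla f}{\nabla f}\,d\gamma .
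\]
By Gross's theorem (see \cite[Section 5.2]{BGL}), $\|P_th\|_p\le\|h\|_2$ for $t=\frac12\sqrt{\CLS(\mu)}\log p$. Lemma \ref{lem:sub} then gives $\|h\|_p\le t+\|h\|_2$. We conclude with \eqref{eq:hp} and $2\CP(\mu)\le\CLS(\mu)$.
\end{proof}

Regular measures have full support, so the diameter enters through Gaussian convolutions.

\begin{lemma}\label{lem:doubling}
Let $\mu$ be regular. Assume that it is the law of $Y_0+\delta X$, where $\delta>0$, $X$ has law $\gamma$, and $Y_0$ is independent of $X$ with values in a compact convex set $K$ of diameter at most $D$. Then, for $p\ge2$ and $t\ge4\delta$,
\[
\|h\|_{2p}\le t+\exp\Big(\frac{D^2}{2pt^2}\Big)\|h\|_p .
\]
\end{lemma}

\begin{proof}
We first check that $T(x)-\delta x\in K$ for all $x$. We have $\nabla W(y)=(y-a(y))/\delta^2$, where $a(y)=\E(Y_0\mid Y_0+\delta X=y)$ belongs to $K$. Given $v\in\R^n$, let $u(x)=\scal{T(x)-\delta x}{v}$ and $b=\max_{y\in K}\scal{y}{v}$. By \eqref{eq:first} and the definition of $\LL$,
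\[
\LL u=-\scal{x}{v}+\delta\scal{\nabla W(T)}{v}=\frac{u-\scal{a(T)}{v}}\delta\ge\frac{u-b}\delta .
\]
Since $u$ is Lipschitz and $\LL u$ grows at most linearly, \eqref{eq:ibp} extends to $f=u$ and $g=(u-b)_+$. It gives $\int(u-b)_+^2\,d\gamma\le0$. Thus $u\le b$ for every $v$, which proves the claim.

Let $\rho$ be the Riemannian distance of the metric $M$. Using the straight segment from $x$ to $x'$, we find
\[
\rho(x,x')^2\le\scal{T(x)-T(x')}{x-x'}\le D|x-x'|+\delta|x-x'|^2 .
\]
As $t\ge4\delta$, this implies
\begin{equation}\label{eq:distance}
\frac{\rho(x,x')^2}t\le\frac{|x-x'|^2}2+\frac{D^2}{t^2}.
\end{equation}
Since $\Ric\ge0$, Wang's Harnack inequality \cite{Wang} (see also \cite[Section 5.6]{BGL}) applies:
\[
\big(P_th(x)\big)^p\le P_t(h^p)(x')\,\exp\Big(\frac{p\,\rho(x,x')^2}{4(p-1)t}\Big).
\]
Let $f=2\log P_t(h^p)$, which is a bounded function. We square the last inequality and use $p/(p-1)\le2$ and \eqref{eq:distance}, to get
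\[
(P_th)^{2p}\le e^{D^2/t^2}e^{\widetilde f},
\qquad\text{where}\quad
\widetilde f(x)=\inf_{x'}\Big\{f(x')+\frac{|x-x'|^2}2\Big\}.
\]
The dual form of Talagrand's transport inequality \cite{BG} states that $\int e^{\widetilde f}d\gamma\le\exp\int f\,d\gamma$. By Jensen's inequality, the right-hand side is at most $\|h\|_p^{2p}$. So $\|P_th\|_{2p}\le e^{D^2/(2pt^2)}\|h\|_p$, and Lemma \ref{lem:sub} ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
The lower bound is \eqref{eq:lower}, which is Gaussian concentration for the functions $\scal{T}{\theta}$. For the upper bound, write $\sigma=\sigma(\mu)$ and $\psi=\psi(\mu)$. Take the measures $\mu_k$ from the proof of Theorem \ref{thm:sobolev}, and let $h_k=\scal{M_k\theta}{\theta}$. Since $\nu_k\le2\mu$, the usual description of subgaussian variables by their tails gives $\psi(\nu_k)\le C\psi$. Hence $\psi(\mu_k)\le C\psi$ for large $k$. By \eqref{eq:hp}, Lemma \ref{lem:logp}, and Theorems \ref{thm:KLS} and \ref{thm:LSI},
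\[
\|h_k\|_p\le C\min\{\sigma\sqrt p,\ \psi\log p\}\qquad(p\ge2).
\]
Fix $p\ge2$ and an integer $m$, and set $t_j=2^{-j/4}D/\sqrt p$. For large $k$ we have $t_j\ge4/k$ for all $0\le j<m$, so Lemma \ref{lem:doubling} gives
\[
\|h_k\|_{2^{j+1}p}\le t_j+\exp\big(2^{-1-j/2}\big)\,\|h_k\|_{2^jp}\qquad(0\le j<m).
\]
As $\sum_j2^{-1-j/2}<2$ and $\sum_j2^{-j/4}<7$, it follows that $\|h_k\|_{2^mp}\le e^2\big(\|h_k\|_p+7D/\sqrt p\big)$. We let $k\to\infty$ using \eqref{eq:weak}, and then $m\to\infty$. Since $\theta$ is arbitrary and $M\ge0$, we obtain
\[
\Lip(T)\le C\Big(\min\{\sigma\sqrt p,\ \psi\log p\}+\frac D{\sqrt p}\Big)\qquad\text{for all }p\ge2 .
\]
The choices $p=2D/\sigma$ and $p=2+(D/\psi)^2$ give the two bounds.
\end{proof}

The bound $\sqrt{\sigma(\mu)D}$ is attained by the exponential law conditioned on $[0,D]$, $D\ge1$, for which $\sigma(\mu)\le C$ and $\psi(\mu)\ge c\sqrt D$. The logarithm in the second bound is also necessary, already in the plane.

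\begin{proposition}\label{prop:example}
For $D\ge2$, let $\mu$ have density proportional to $e^{-y_2^2/2}$ on the triangle $\Delta=\{y\in\R^2;\ |y_1|<y_2<D\}$. Then $\psi(\mu)\le C$, while the Brenier map from $\gamma$ to $\mu$ satisfies $\Lip(T)\ge\frac18\log D-C$.
\end{proposition}

\begin{proof}
The normalizing constant is $z=2(1-e^{-D^2/2})\in[1,2]$. The first assertion holds because $|y|\le\sqrt2\,y_2$ on $\Delta$ and $\mu(y_2>s)\le2e^{-s^2/2}$. For the second one, we may assume that $D$ is large and that $L=\Lip(T)\le\log D$.

The map $T$ is a smooth diffeomorphism from $\R^2$ onto $\Delta$ (see \cite{CEF}). Its inverse is $S=(S_1,S_2)=\nabla\Psi$, where $\nabla^2\Psi\ge\Id/L$, and $\Psi$ is even in $y_1$ by uniqueness. The Monge--Amp\`ere equation reads
\[
\ell(y):=|S(y)|^2-y_2^2=2\log\Big(\frac z{2\pi}\det\nabla^2\Psi(y)\Big).
\]
In particular $\ell\ge-2\log(2\pi L^2)\ge-\log D$. To bound $\ell$ from above, we change variables:
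\[
\int_\Delta e^{\ell/2-|S|^2/D^2}dy=\frac z{2\pi}\int_{\R^2}e^{-|x|^2/D^2}dx\le D^2 .
\]
Where $\ell\ge0$, the exponent on the left is at least $\ell/4-1$. As $\Delta$ has area $D^2$, we get $\int_\Delta e^{\ell_+/4}dy\le4D^2$. So there is $b\in[\sqrt D,2\sqrt D]$ with $\int_b^De^{\ell_+(b,s)/4}ds\le4D^2$. Since $\ell_+\le8\log D+4D^{-2}e^{\ell_+/4}$, this gives
\begin{equation}\label{eq:error}
\int_b^D\Big(\frac{\ell_+(b,s)}2+\log D\Big)\frac{ds}s\le C\log^2D .
\end{equation}

For $b<s<D$, let $g(s)=\Psi(b,s)-\Psi(0,s)$. We have $S_1(0,s)=0$, so convexity gives
\[
\frac{b^2}{2L}\le g(s)\le b\,S_1(b,s).
\]
Consequently
\[
S_2(b,s)\le\sqrt{s^2+\ell(b,s)-S_1(b,s)^2}\le s+\frac{\ell_+(b,s)}{2s}-\frac{g(s)^2}{2b^2s}.
\]
By symmetry, $s\mapsto S_2(0,s)$ is an increasing bijection from $(0,D)$ onto $\R$. It does not vanish on $(b,D)$, where its square is at least $s^2-\log D$. So it is positive there, and $S_2(0,s)\ge s-(\log D)/s$. As $g'(s)=S_2(b,s)-S_2(0,s)$, we obtain
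\[
\Big(\frac{b^2}g\Big)'(s)\ge\frac1{2s}-\frac{4L^2}{b^2}\Big(\frac{\ell_+(b,s)}2+\log D\Big)\frac1s .
\]
We integrate over $(b,D)$, and use $0<b^2/g\le2L$ together with \eqref{eq:error}:
\[
2L\ge\frac12\log\frac Db-\frac{C\log^4D}D\ge\frac14\log D-C.\qedhere
\]
\end{proof}

\section{Restrictions to large convex sets}\label{sec:restriction}

An isotropic log-concave measure may have $\psi(\mu)=\infty$, in which case it is not a Lipschitz image of any Gaussian measure. Combining the two previous sections, we show that this obstruction is carried by a set of small measure.

\begin{theorem}\label{thm:restriction}
Let $\mu$ be a log-concave probability measure on $\R^n$, $n\ge2$. There is a convex body $K$ with $\mu(K)\ge1-1/n$ such that the Brenier map from $\gamma$ to $\mu(\,\cdot\,|K)$ has Lipschitz constant at most $C\sigma(\mu)\log^{3/2}n$.
\end{theorem}

We start from a decomposition in the spirit of the Gaussian comparison of Eldan and Lehec \cite{EL}. Here it follows from Theorem \ref{thm:sobolev} and the rotation argument of Maurey and Pisier \cite{Pisier}.

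\begin{lemma}\label{lem:decomposition}
Let $\mu$ be a centered log-concave probability measure on $\R^n$, $n\ge2$, and let $L=C_0\sigma(\mu)\sqrt{\log n}$, where $C_0$ is a large universal constant. There are random vectors $U$ and $R$ such that $U+R$ has law $\mu$, $\mathrm P(|R|>L)\le1/(4n)$, and
\[
\mathrm P\big(\scal{U}{\theta}>s\big)\le e^{-s^2/(8L^2)}\qquad\text{for all }|\theta|=1,\ s\ge0 .
\]
\end{lemma}

\begin{proof}
Let $\lambda=\|M\|_\op$. By \eqref{eq:moments} with $p=6\log n$, and for $C_0$ large enough,
\[
\int\lambda\,\mathbf 1_{\{\lambda>L\}}\,d\gamma\le L\int(\lambda/L)^p\,d\gamma\le Ln\,e^{-p}=Ln^{-5}.
\]
Let $X$, $X'$ be independent of law $\gamma$, and put $X_\alpha=X\sin\alpha+X'\cos\alpha$. For each $\alpha$, the vector $X_\alpha$ and its derivative $\dot X_\alpha$ are independent of law $\gamma$. Since $T$ belongs to the Sobolev space $W^{1,2}(\gamma)$ and has mean zero,
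\[
T(X)=\E\big(T(X)-T(X')\,\big|\,X\big)=\E\Big(\int_0^{\pi/2}M(X_\alpha)\dot X_\alpha\,d\alpha\ \Big|\ X\Big).
\]
Define $U$ and $R$ by replacing $M$ in the last expression with $M\mathbf 1_{\{\lambda\le L\}}$ and $M\mathbf 1_{\{\lambda>L\}}$ respectively. Jensen's inequality gives $\E\,e^{\scal{U}{v}}\le e^{\pi^2L^2|v|^2/8}\le e^{2L^2|v|^2}$ for all $v$, which implies the tail bound. Moreover $\E|R|\le\frac\pi2\sqrt n\,Ln^{-5}\le L/(4n)$, and we conclude by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:restriction}]
We may assume that $\mu$ is centered. Write $\sigma=\sigma(\mu)$, and let $L$, $U$, $R$ be as in Lemma \ref{lem:decomposition}. For each integer $j\ge j_0=\lceil\log(8n)\rceil$, we build a closed convex set $K_j$ as follows. Start from $\R^n$. As long as some half-space $\{\scal{y}{\theta}>5L\sqrt j\}$ with $|\theta|=1$ meets the current set in $\mu$-measure greater than $e^{-j}$, remove this half-space. The removed pieces are disjoint, so the procedure stops after at most $e^j$ steps. Let
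\[
K=\{|y|\le2n\sigma\}\cap\bigcap_{j\ge j_0}K_j .
\]
If $|R|\le L$ and $U+R\notin K_j$, then $\scal{U}{\theta}>4L\sqrt j$ for one of at most $e^j$ fixed directions $\theta$. By Lemma \ref{lem:decomposition} and Chebyshev's inequality,
\[
1-\mu(K)\le\frac{n\sigma^2}{(2n\sigma)^2}+\frac1{4n}+\sum_{j\ge j_0}e^je^{-2j}\le\frac3{4n}.
\]

The measure $\nu=\mu(\,\cdot\,|K)$ is log-concave, and $\nu\le2\mu$. By construction, for every unit vector $\theta$,
\[
\nu\big(\scal{y}{\theta}>5L\sqrt j\big)\le2e^{-j}\qquad(j\ge j_0).
\]
For $1\le j<j_0$, the exponential tail bound for log-concave variables gives $\nu(\scal{y}{\theta}>C\sigma j)\le2e^{-j}$, and in this range $\sigma j\le CL\sqrt j$. Hence $\psi(\nu)\le CL$. The diameter of $K$ is at most $4n\sigma$, and $a\mapsto a\log(2+4n\sigma/a)$ is increasing. By Theorem \ref{thm:lip}, the Brenier map from $\gamma$ to $\nu$ has Lipschitz constant at most
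\[
CL\log\Big(2+\frac{4n\sigma}L\Big)\le C\sigma\log^{3/2}n.\qedhere
\]
\end{proof}

\begin{remark}
For a product of standard exponential laws, conditioning on a set of measure at least $1-1/n$ leaves mass at least $n^{-1/2}-n^{-1}$ on $\{y_1>\frac12\log n\}$. By \eqref{eq:lower}, the exponent $3/2$ in Theorem \ref{thm:restriction} therefore cannot be lowered below $1/2$, whatever the transport map. We have not determined the optimal exponent. We also leave open whether every log-concave measure with $\psi(\mu)<\infty$ is a $C\psi(\mu)$-Lipschitz image of $\gamma$. Proposition \ref{prop:example} shows that the Brenier map does not achieve this.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{Ando} T.~Ando, Comparison of norms $|||f(A)-f(B)|||$ and $|||f(|A-B|)|||$, \emph{Math. Z.} 197 (1988).

\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

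\bibitem{BK} K.~Balasubramanian and S.~Kasiviswanathan, A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures, arXiv:2610.07728.

\bibitem{BKL} P.~Bizeul, B.~Klartag and J.~Lehec, Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture, arXiv:2610.05474.

\bibitem{BG} S.~G.~Bobkov and F.~G\"otze, Exponential integrability and transportation cost related to logarithmic Sobolev inequalities, \emph{J. Funct. Anal.} 163 (1999).

\bibitem{Caf} L.~A.~Caffarelli, Monotonicity properties of optimal transportation and the FKG and related inequalities, \emph{Comm. Math. Phys.} 214 (2000).

\bibitem{CT} R.~Y.~Chen and J.~A.~Tropp, Subadditivity of matrix $\varphi$-entropy and concentration of random matrices, \emph{Electron. J. Probab.} 19 (2014).

\bibitem{CK} Y.~Chen and B.~Klartag, Digesting the proof of the sharp thin-shell inequality, arXiv:2607.23307.

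\bibitem{CEF} D.~Cordero-Erausquin and A.~Figalli, Regularity of monotone transport maps between unbounded domains, \emph{Discrete Contin. Dyn. Syst.} 39 (2019).

\bibitem{EL} R.~Eldan and J.~Lehec, Bounding the norm of a log-concave vector via thin-shell estimates, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116, Springer, 2014.

\bibitem{Huet} N.~Huet, Spectral gap for some invariant log-concave probability measures, \emph{Mathematika} 57 (2011).

\bibitem{KLS} R.~Kannan, L.~Lov\'asz and M.~Simonovits, Isoperimetric problems for convex bodies and a localization lemma, \emph{Discrete Comput. Geom.} 13 (1995).

\bibitem{Kla23} B.~Klartag, Logarithmic bounds for isoperimetry and slices of convex sets, \emph{Ars Inven. Anal.} (2023).

\bibitem{KK} B.~Klartag and A.~V.~Kolesnikov, Eigenvalue distribution of optimal transportation, \emph{Anal. PDE} 8 (2015).

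\bibitem{KolSurvey} A.~V.~Kolesnikov, Mass transportation and contractions, arXiv:1103.1479.

\bibitem{KolHess} A.~V.~Kolesnikov, Hessian metrics, $CD(K,N)$-spaces, and optimal transportation of log-concave measures, \emph{Discrete Contin. Dyn. Syst.} 34 (2014).

\bibitem{MS23} D.~Mikulincer and Y.~Shenfeld, On the Lipschitz properties of transportation along heat flows, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2327, Springer, 2023.

\bibitem{MS24} D.~Mikulincer and Y.~Shenfeld, The Brownian transport map, \emph{Probab. Theory Related Fields} 190 (2024).

\bibitem{Mil09} E.~Milman, On the role of convexity in isoperimetry, spectral gap and concentration, \emph{Invent. Math.} 177 (2009).

\bibitem{Mil18} E.~Milman, Spectral estimates, contractions and hypercontractivity, \emph{J. Spectr. Theory} 8 (2018).

\bibitem{LSI} OpenAI, A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures, preprint, September 2026, \texttt{github.com/openai/math}.

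\bibitem{Pisier} G.~Pisier, Probabilistic methods in the geometry of Banach spaces, in \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986.

\bibitem{SZ} Song and Zhang, An $O(1)$ bound for the KLS constant, preprint, 2026.

\bibitem{Villani} C.~Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

\bibitem{Wang} F.-Y.~Wang, Logarithmic Sobolev inequalities on noncompact Riemannian manifolds, \emph{Probab. Theory Related Fields} 109 (1997).

\end{thebibliography}

\end{document}
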